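# Spectral gap and phase boundaries of the $S=\frac12$ quantum spin chain with bond alternation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $S=1/2$ chain in which $XXZ$ bonds of anisotropy $\lambda$ alternate with Heisenberg bonds of strength $\beta$. Its phase diagram was estimated from series expansions by Yamanaka, Hatsugai and Kohmoto. We prove that two continuous curves $\beta_-(\lambda)\le\beta_+(\lambda)$ divide the whole quadrant $\lambda\ge0$, $\beta>0$ into a gapped Haldane phase, a Néel phase and a gapped dimer phase. The curves coincide for $\lambda\le1$ and are distinct for $\lambda>4$. The gap closes on them. The Haldane phase also contains the ferromagnetic couplings $-\beta_-(\lambda)<\beta<0$. In the entire $\lambda$-$\beta$ plane, we prove that a gap $\gamma$ survives any change of the couplings of order $\gamma^2$. The proofs combine a random-cluster representation with two zero-field consequences of the Lee–Yang theorem, and use no numerical input.

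## I. Introduction

This paper concerns the ground state of

$$H=\sum_j\big(S^x_{2j}S^x_{2j+1}+S^y_{2j}S^y_{2j+1}+\lambda S^z_{2j}S^z_{2j+1}\big)+\beta\sum_j{\bf S}_{2j-1}\cdot{\bf S}_{2j}.\tag{1.1}$$

We take a ring of $2N$ sites with $N\ge4$ even. The gap $\Delta_N(\lambda,\beta)$ is the difference between the two lowest eigenvalues, counted with multiplicity. For $\beta=0$ and $\lambda>-1$ the ground state is a product of singlets. The point $\lambda=\beta=1$ is the uniform Heisenberg antiferromagnet, and $\beta\to-\infty$ gives the $S=1$ $XXZ$ chain.

Hida [2] found numerically that, at $\lambda=1$, the gap and the string order persist from $\beta=0$ to this limit. Kohmoto and Tasaki [3] related the string order to a hidden $Z_2\times Z_2$ symmetry through the Ashkin–Teller mapping of Ref. [4]. Yamanaka, Hatsugai and Kohmoto [1] then estimated the phase diagram by Padé analysis of series in $\beta$. For antiferromagnetic couplings they found a Haldane phase (A) and a dimer phase (E). These are separated by a line that splits at $\lambda=1$ into two lines enclosing a Néel phase (F).

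Only small parts of this diagram have been proved. Perturbation theory gives the gap for small $|\beta|$ [3,5]. For $\lambda=1$ and $\beta>0$, the loop representation [6] and results on the quantum random-cluster model [7] locate the transition at $\beta=1$. The computer-assisted proof of the Haldane gap [8] covers $\lambda=1$, $\beta=-\infty$. With the same method, which needs a finite-size certificate for each choice of couplings, Lu [9] treated $\lambda=1$, $\beta=1/3$.

The closest classical result is the phase diagram of the isotropic ferromagnetic Ashkin–Teller model, due to Aoun, Dober and Glazman [10]. Its transitions are located relative to a self-dual line, whereas (1.1) has only one self-dual point in the quadrant. That work also does not treat spectral gaps.

Our purpose is to establish the phases and the gap up to the transition lines, and to extend them to couplings of the opposite sign. The cluster analysis follows the strategy of Refs. [10,11]. The main new ingredient is a use of the Lee–Yang theorem at zero field. That theorem is known to produce a gap in a nonzero field [12]. We show that at zero field it makes one two-point function control both the first excitation and the response to the couplings.

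Throughout, $c$ and $C$ are positive constants independent of $N$.

## II. The string operators and the $Z_2\times Z_2$ symmetry

### A. Two Ashkin–Teller pictures

Let bond $b$ join sites $b$ and $b+1$, and put $g^\alpha_b=-4S^\alpha_bS^\alpha_{b+1}$. Then

$$H=-\tfrac14\sum_{b,\alpha}J_b^\alpha g_b^\alpha ,$$

where $J_b=(1,1,\lambda)$ on even bonds and $J_b=(\beta,\beta,\beta)$ on odd bonds.

An *even $\alpha$-string* of length $n$ is the product of $g^\alpha_b$ over $n$ consecutive even bonds. Odd strings are defined likewise. The even $z$-string is the operator $D^z$ of Ref. [1], and the even $x$-string plays the role of their $D^{xy}$. Strings of a given type are *ordered* if their ground-state expectations are at least $c$, and they *decay* if these are at most $Ce^{-cn}$ in modulus. Both bounds are required for all $n\le N/2$ and all large $N$.

The $g^\alpha_b$ square to one and satisfy $g^x_bg^y_b=g^z_b$. Two of them anticommute exactly when they lie on adjacent bonds and have different axes. The center of this algebra is generated by the products over all even bonds and over all odd bonds. Their values form two triples of signs $\chi_e,\chi_o$, each with product one. We write $1$ for the trivial triple.

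Each pair $(\chi_e,\chi_o)$ labels one irreducible representation, of dimension $4^{N-1}$. Let $E(\chi_e,\chi_o)$ be its lowest energy. The spin ring is the sum of the four representations with $\chi_e=\chi_o$.

In the *even picture* we put a four-state spin $s=(s^x,s^y,s^z)\in\{\pm1\}^3$, with $s^xs^ys^z=1$, on each even bond. We represent

$$g^\alpha_b=f^\alpha_b\quad(b\text{ even}),\qquad g^\alpha_b=s^\alpha_{b-1}s^\alpha_{b+1}\quad(b\text{ odd}),\tag{2.1}$$

where $f^\alpha$ reverses the two components other than $\alpha$. On one odd bond we insert the signs $\chi_o^\alpha$. This is an Ashkin–Teller ring with *charge* $\chi_e$ and *twist* $\chi_o$. Even bonds give transverse fields, odd bonds give couplings, and odd strings become two-point functions. The *odd picture* is obtained by exchanging the parities.

We use the even picture for $\lambda\ge0$ and the odd picture for $\beta>0$. By the Perron–Frobenius theorem, the Ashkin–Teller ground state is then unique, positive and of trivial charge, whatever the signs of the couplings. If the couplings are nonnegative, a twist cannot lower the energy. For $\lambda\ge0$ and $\beta>0$, the ground state of (1.1) is therefore unique and lies in the sector $(1,1)$.

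The same identification applies to an open chain whose sites are paired by even bonds. In the even picture this chain has free ends. In the odd picture its trivial sector has both end spins fixed to $+$. Let $m_e^\alpha$ be the bulk magnetization $\langle s^\alpha\rangle$ in the odd picture, in the limit of long chains. Define $m_o^\alpha$ by exchanging the parities.

### B. Correlation inequalities

The Trotter formula turns either picture into an Ising system with weight $\exp\sum_AJ_As_A$, where the $s_A$ are products of spin components.

The couplings in the time direction are nonnegative. To see this, expand $\prod_\alpha(1+t_\alpha f^\alpha)=w_0+\sum_\alpha w_\alpha f^\alpha$ with $0\le t_\alpha<1$. The $x$ coupling is $\frac14\log(w_0w_x/w_yw_z)$, and

$$w_0w_x-w_yw_z=t_x(1-t_y^2)(1-t_z^2)\ge0 .$$

Take two such systems with $|J_A|\le J'_A$, and independent samples $s,s'$. Ginibre's inequality [13] says that any product of factors $s_A'\pm s_A$ has nonnegative expectation. It gives

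$$|\langle s_A\rangle|\le\langle s_A\rangle',\qquad\langle s_As_B\rangle'\ge\langle s_A\rangle'\langle s_B\rangle',\tag{2.2}$$

and Lebowitz's inequality [14],

$$\langle s_As_B\rangle'-\langle s_As_B\rangle\ge\big|\langle s_A\rangle'\langle s_B\rangle-\langle s_A\rangle\langle s_B\rangle'\big|.\tag{2.3}$$

Let a star denote reversal of the signs of a fixed set of couplings. The partition functions satisfy

$$\mathcal Z^*/\mathcal Z\ge\mathcal Z'^*/\mathcal Z'.\tag{2.4}$$

Indeed, let $V$ and $V'$ be the sums of the terms to be reversed. Then $\mathcal Z^*\mathcal Z'-\mathcal Z\mathcal Z'^*$ is a positive multiple of the expectation of $\sinh[V'(s')-V(s)]$ in the systems without those terms. This is nonnegative by Ginibre's inequality.

### C. Clusters

Here $\lambda\ge0$ and $\beta>0$. We use a continuous-time form of the representation of Ref. [15]. Put $p^\alpha_b=(1+g^\alpha_b)/2$. Let $a=y$ for $\lambda\le1$ and $a=z$ for $\lambda>1$. Up to a constant, $-H$ is a sum of the following projectors with the following rates.

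| Bonds | Projectors and rates |
|---|---|
| odd | $p^xp^a$ at rate $\beta$ |
| even, $\lambda\le1$ | $p^xp^y$ at rate $\lambda$; $p^x$ and $p^y$ each at rate $(1-\lambda)/2$ |
| even, $\lambda>1$ | $p^xp^z$ at rate $1$; $p^z$ at rate $(\lambda-1)/2$ |

Expand $e^{-2TH}$ between products of singlets. This gives a measure on *marks*, each specified by a bond, a time and a projector. Ground-state expectations are obtained as $T\to\infty$.

*Family 1* consists of the factors $p^x$ on even bonds and $p^a$ on odd bonds. *Family 2* consists of the other factors. In either picture, one family acts only on the Ising variable $s^x$ and the other only on $s^a$.

Draw a time line, or *column*, over each bond. A factor on bond $b$ *cuts* column $b$ and *bridges* columns $b\pm1$. Each family thus defines one graph on the even columns and one on the odd columns. These two graphs are planar duals.

Fix a parity of columns and use the corresponding picture. A bridge forces two Ising variables to agree, and a cut has all matrix elements equal to $1/2$. A configuration therefore has weight

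$$\prod_{\rm marks}({\rm rate})\ \prod_{i=1,2}2^{\,k_i-n_i},\tag{2.5}$$

where $k_i$ and $n_i$ count the clusters and cuts of family $i$. Either parity gives the same measure, since both compute the same amplitude.

The expectation of an $x$- or $a$-string is the probability that the two columns at its ends are connected at time zero. Even $x$-strings and odd $a$-strings use family 1, and the other two types use family 2. A product of two strings from different families gives the probability of both connections.

Order the configurations by adding bridges and removing cuts. Since each $k_i$ is supermodular, (2.5) satisfies the FKG lattice condition. We use three standard consequences of this form:

1. Increasing events are positively correlated, also after conditioning on a set of marks.
2. Given the exterior of a box, the law inside is dominated by the *wired* law, in which the boundary counts as one cluster in each family.
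3. The conditional intensity of each mark lies between a quarter of its rate and its rate.

These statements, and the argument of Lemma 3 below, are applied with the marks restricted to a fine time grid. All bounds are uniform in the mesh.

For any of the four graphs, let $\Lambda_n$ be the box extending $n$ columns and $n$ time units each way from the origin. Let $\theta_n$ be the wired probability in $\Lambda_{2n}$ that the origin is connected to $\partial\Lambda_n$, with $\theta_0=1$. Then $\theta_n$ decreases to the corresponding magnetization $m$.

## III. Phase diagram

We state the results before the detailed analysis. The phases are lettered as in Ref. [1].

**Theorem 1.** *There are continuous nondecreasing functions $\beta_-\le\beta_+$ on $[0,\infty)$ with the following properties.*

1. *Haldane phase (A). If $\lambda\ge0$ and $|\beta|<\beta_-(\lambda)$, then $\liminf\Delta_N>0$. All even strings are ordered and all odd strings decay.*
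2. *Dimer phase (E). If $\lambda$ is real and $\beta>\beta_+(|\lambda|)$, then $\liminf\Delta_N>0$. All odd strings are ordered and all even strings decay.*
3. *Néel phase (F). If $\lambda\ge0$ and $\beta_-(\lambda)<\beta<\beta_+(\lambda)$, the $z$-strings of both parities are ordered and all other strings decay. Moreover $(-1)^{i-j}\langle S^z_iS^z_j\rangle\ge c$ for all $i,j$ and all large $N$.*
4. *Closing of the gap. If $\lambda\ge0$ and $\beta_-\le\beta\le\beta_+$, then $\Delta_N\to0$. As $\beta$ approaches $\beta_-$ from below or $\beta_+$ from above, $\limsup\Delta_N\le C|\beta-\beta_\mp|^{1/2}$.*
5. *Location of the lines. For $0\le\lambda\le1$,*
$$\max(\tfrac12,\lambda)\le\beta_-=\beta_+\le1.$$
*For $\lambda\ge1$,*
$$1\le\beta_-\le\min(2,\lambda),\qquad\max(1,\tfrac\lambda2)\le\beta_+\le\lambda.$$

Thus there is a single transition, with no critical fan, for $0\le\lambda\le1$. There are two transitions for $\lambda>4$. The isotropic chain is gapped for every $\beta>-1$ other than $\beta=1$.

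**Theorem 2.** *For every bounded region of the $\lambda$-$\beta$ plane there is $c>0$ with the following property. Let $q,q'$ lie in the region, let $N$ be even, and let $0<\gamma\le1$. If $\Delta_N(q)\ge\gamma$ and $|q-q'|\le c\gamma^2$, then $\Delta_N(q')\ge c\gamma$.*

Hence the set where $\liminf\Delta_N>0$ is open, and $\liminf\Delta_N$ vanishes at its boundary at least as fast as the square root of the distance. For all signs of the couplings, a phase with a unique gapped ground state cannot end with a jump of the gap.

### Limiting cases

In Sec. V B we show that

$$\beta_-=\sup\{\beta:m^x_e>0\},\qquad\beta_+=\sup\{\beta:m_e^a>0\},$$

and that these agree for $\lambda\le1$. The bounds in item 5 then follow from (2.2) in the odd picture.

*1. Ising limits.* The chain $-J\sum\sigma^z\sigma^z-\Gamma\sum\sigma^x$ is magnetized exactly when $J>\Gamma$ [16]. We compare with it in three ways, as Pfister did for the classical model [17].

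- Keeping only the $x$ coupling gives $J=1/4$ and $\Gamma=\beta/2$. Hence $\beta_-\ge1/2$.
- Keeping only the $z$ coupling gives $J=\lambda/4$ and $\Gamma=\beta/2$. Hence $\beta_+\ge\lambda/2$ for $\lambda>1$.
- Pinning $s^z=+1$ everywhere gives $J=1/2$ and $\Gamma=\beta/4$. Hence $\beta_-\le2$.

The asymptotes proposed in Ref. [1] for Lines 2 and 3 are therefore exact one-sided bounds.

*2. The line $\lambda=1$.* A shift by one site exchanges the parities and sends $\beta$ to $1/\beta$. The odd $x$-strings have threshold $\beta_+$ (Sec. V B), so $\beta_+=1/\beta_-$. Thus $\beta_\pm(1)=1$.

*3. Variation of $\lambda$.* By (2.2), $\beta_\pm$ are nondecreasing. For $\kappa>1$, the point $(\kappa\lambda,\kappa\beta)$ is equivalent to fields $\beta$ and couplings $(1/\kappa,1/\kappa,\lambda)$. Hence $\beta_\pm(\kappa\lambda)\le\kappa\beta_\pm(\lambda)$. This gives the remaining bounds and continuity for $\lambda>0$. Continuity at $\lambda=0$ is proved in Sec. V D.

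## IV. Lee–Yang inequalities

### A. Outline of the method

Let $X,Y,Z$ be Pauli matrices. We call a Hamiltonian *Lee–Yang* if

$$H=-\sum_b\big(K^z_bZ_bZ_{b+1}+K^x_bX_bX_{b+1}+K^y_bY_bY_{b+1}\big),\qquad K_b^z\ge|K^x_b|,|K^y_b|.\tag{4.1}$$

Every point of the $\lambda$-$\beta$ plane can be brought to this form. Take for $Z$ the $x$ axis if $|\lambda|\le1$ and the $z$ axis if $|\lambda|\ge1$. Then rotate some spins by $\pi$ to make every $ZZ$ coupling ferromagnetic. This is consistent around the ring because $N$ is even. The same rotations serve throughout each closed region cut out by the lines $\beta=0$ and $\lambda=\pm1$.

The *symbol* of an operator $O$ is $\sum_{A,B}O_{AB}z^Aw^B$, where $A$ and $B$ are the sets of down spins. We use the following facts [18,19].

- For (4.1) and $T\ge0$, the symbol of $e^{-TH}$ has no zeros in the open unit polydisc.
- Products, traces and limits of operators with this property either retain it or vanish identically. This also holds jointly with additional analytic parameters.

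We also use the Rayleigh inequality [20]. If a real multi-affine polynomial $F$ has no zeros when all its variables lie in the upper half-plane, then at real arguments

$$F\,\partial_1\partial_2F\le\partial_1F\,\partial_2F.\tag{4.2}$$

Suppose that the ground state $\psi_0$ of (4.1) is unique. For space-time points $u=(i,t)$ and $v=(j,t')$, put

$$G(u,v)=\langle\psi_0|Z_ie^{-|t-t'|(H-E_0)}Z_j|\psi_0\rangle.$$

**Lemma 1.** *For some site $j$, the vector $Z_j\psi_0$ has a nonzero component in the first excited level.*

*Proof.* Choose real orthonormal eigenvectors $\psi_n$ in the basis $|\eta\rangle$, $\eta\in\{\pm1\}^{2N}$. Put $\psi_n(\vartheta)=\sum_\eta\psi_n(\eta)e^{i\vartheta\cdot\eta}$ and

$$P(\vartheta,\vartheta')=\sum_ne^{-TE_n}\psi_n(\vartheta)\psi_n(\vartheta').$$

Up to a phase factor, $P$ is the symbol of $e^{-TH}$ at $z=e^{-2i\vartheta}$, $w=e^{-2i\vartheta'}$. It is real for real angles, because $H$ is real and invariant under reversal of all spins.

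After division by the cosines of the angles, $P$ is a real multi-affine polynomial in their tangents. It has no zeros when all the tangents lie in the lower half-plane, and hence none in the upper. Applying (4.2) to the pair $\vartheta_j,\vartheta'_j$ gives

$$\sum_{n<n'}e^{-T(E_n+E_{n'})}W_{nn'}(\vartheta)W_{nn'}(\vartheta')\le0,\qquad W_{nn'}=\psi_n\partial_j\psi_{n'}-\psi_{n'}\partial_j\psi_n.$$

Keep the leading order as $T\to\infty$. With $n$ running over the first excited level, we obtain

$$\sum_nW_{0n}(\vartheta)W_{0n}(\vartheta')\le0\quad\text{for all real }\vartheta,\vartheta'.\tag{4.3}$$

Since $\psi_0(-\eta)=\pm\psi_0(\eta)$, the average of $W_{0n}$ over the angles is $\pm2i\langle\psi_n|Z_j|\psi_0\rangle$. Suppose all these matrix elements vanish. Then the left side of (4.3) has zero average, so it vanishes identically.

Now set $\vartheta'=-\vartheta$ and use $W_{0n}(-\vartheta)=-\overline{W_{0n}(\vartheta)}$. This gives $W_{0n}\equiv0$. If that held for every $j$, then $\psi_n/\psi_0$ would be constant, contradicting orthogonality. ∎

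Let $y=(k,\tau)$ and $y'=(k+1,\tau)$, with $\tau$ different from the times of $u$ and $v$. Brackets denote time-ordered ground-state expectations, and a semicolon denotes truncation.

**Lemma 2.** *We have $G\ge0$. For $L=X,Y$ or $Z$,*

$$|\langle Z_uZ_v;L_yL_{y'}\rangle|\le3B\sqrt{G(u,v)}+B^2,\tag{4.4}$$

*where $B=\sqrt{G(u,y)G(v,y')}+\sqrt{G(u,y')G(v,y)}$.*

*Proof.* The symbol of $1+\zeta(Z\pm iX)$ is $1+zw+\zeta[1-zw\pm i(z+w)]$. For $|z|,|w|<1$,

$${\rm Re}\,\big\{[1-zw\pm i(z+w)](1+\bar z\bar w)\big\}\ge(1-|zw|)(1-|z|)(1-|w|)>0.$$

The symbol therefore has no zeros when ${\rm Re}\,\zeta>0$. The same holds for $1+\zeta(Z\pm iY)$, by a rotation about $Z$, and for $1+\zeta Z$.

Take $L=X$ or $Y$, and put

$$O_1=Z_u,\quad O_2=Z_v,\quad O_3=Z_y\pm iL_y,\quad O_4=Z_{y'}+iL_{y'}.$$

The polynomial $Q(\zeta)=\langle\prod_k(1+\zeta_kO_k)\rangle$ is a limit of normalized traces of the above operators, and $Q(0)=1$. Hence it has no zeros when all ${\rm Re}\,\zeta_k>0$.

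By the symmetry under $\pi$ rotations, only terms with an even number of $Z$'s and an even number of $L$'s survive. Setting $\zeta_k=-i\xi_k$, we obtain the real polynomial

$$Q=1-\sum_{k<l}G_{kl}\xi_k\xi_l+G_4\,\xi_1\xi_2\xi_3\xi_4 .$$

Here $G_{34}=\langle U_\mp\rangle$ and $G_4=\langle Z_uZ_vU_\mp\rangle$, where $U_\mp=Z_yZ_{y'}\mp L_yL_{y'}$. The other $G_{kl}$ are the corresponding values of $G$.

Inequality (4.2) at $\xi=0$ gives $G_{kl}\ge0$. Also $G_4\ge0$, since otherwise $Q$ would vanish at some $\zeta_1=\dots=\zeta_4>0$. For general real $\xi_3,\xi_4$ with product $\rho$, (4.2) reads

$$(G_{13}\xi_3+G_{14}\xi_4)(G_{23}\xi_3+G_{24}\xi_4)+(1-G_{34}\rho)(G_{12}-G_4\rho)\ge0.$$

At fixed $\rho>0$, the infimum of the first term is $B^2\rho$. Thus

$$G_{12}-(G_4+G_{12}G_{34}-B^2)\rho+G_{34}G_4\rho^2\ge0\quad\text{for all }\rho>0.$$

This is equivalent to

$$\big|\sqrt{G_4}-\sqrt{G_{12}G_{34}}\big|\le B.\tag{4.5}$$

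Since $G_{34}\le2$, it follows that $|G_4-G_{12}G_{34}|\le3B\sqrt{G_{12}}+B^2$. Half the sum and half the difference of $U_+$ and $U_-$ give (4.4). ∎

Inequality (4.5) resembles the Ptolemy-type inequalities known for coefficients of Lorentzian polynomials [21]. We use it in the way Glimm and Jaffe used Lebowitz's four-point bound to control the $\varphi^4$ mass [22].

### B. Stability of the gap

We prove the assertion of Theorem 2 for any two Hamiltonians (4.1) with bounded couplings, with $|q-q'|$ replaced by the largest difference $\epsilon$ of their couplings. Theorem 2 then follows by cutting a short segment at $\beta=0$ and $|\lambda|=1$ into at most three pieces.

Let $r$ be the distance on the ring plus the time separation. We use the exponential clustering theorem [23] in the following form. A unique ground state with gap at least $\gamma\in(0,1]$ satisfies $G\le Ce^{-c\gamma r}$, where $c$ and $C$ depend only on the bound on the couplings.

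For the first Hamiltonian we therefore have

$$\sqrt G\le A\varphi,\qquad\varphi=e^{-\mu r}(1+\mu r)^{-3},\qquad\mu=c\gamma\le1,$$

with $A\ge1$ independent of $\gamma$ and $N$. By the triangle inequality, and because one of the two distances is at least $r/2$,

$$\sum_k\int d\tau\,\varphi(u,y)^l\varphi(y,v)^l\le C\mu^{-2}\varphi(u,v)^l\qquad(l=1,2).\tag{4.6}$$

Replacing $y$ by $y'$ in one factor changes only the constant.

Interpolate linearly between the two Hamiltonians with a parameter $\sigma\in[0,1]$. The form (4.1) is preserved. Call $\sigma$ *good* if the ground state is unique and $\sqrt G\le2A\varphi$ everywhere.

By Lemma 1, some $G((j,0),(j,t))$ is bounded below by a positive multiple of $e^{-\Delta_Nt}$. Hence $\Delta_N>2\mu$ at every good point. It follows that the good set is closed. Moreover $\sup\sqrt G/\varphi$ is continuous near any good point, because the ring is finite and $G\le e^{-\Delta_N|t-t'|}$.

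Suppose $[0,\sigma]$ is good. On this interval, first-order perturbation theory, Lemma 2 and (4.6) give

$$\Big|\frac{dG(u,v)}{d\sigma}\Big|\le\epsilon\sum_{k,L}\int d\tau\,|\langle Z_uZ_v;L_yL_{y'}\rangle|\le C\epsilon A^4\mu^{-2}\varphi(u,v)^2.$$

If $C\epsilon A^2\le\mu^2$, integration gives $G\le2A^2\varphi^2$ at $\sigma$. The good interval therefore extends beyond $\sigma$. So all of $[0,1]$ is good, and the second Hamiltonian has gap greater than $2\mu$. ∎

## V. Cluster analysis

### A. Sharpness and duality

In this subsection $\lambda\ge0$ is fixed and $\beta>0$.

**Lemma 3.** *Each of the four graphs has a threshold value of $\beta$ in $[0,\infty]$. On the side where bridges are favored, $m>0$. On the other side, $\theta_n$ decays exponentially.*

*Proof.* We use two results of Duminil-Copin, Raoufi and Tassion [11, Theorem 1.1 and Lemma 3.1].

(i) Let $F$ be an increasing indicator function on $\{0,1\}^E$, under a positive measure satisfying the FKG lattice condition. Then ${\rm Var}\,F\le\sum_e\delta_e\,{\rm Cov}(F,\omega_e)$, where $\delta_e$ is the probability that a given decision tree for $F$ queries $e$.

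(ii) Let $F_n$ be a convergent, uniformly bounded sequence of nonnegative increasing differentiable functions on an interval, with $F_n'\ge nF_n/\sum_{l<n}F_l$. Then there is a threshold below which $F_n$ decays exponentially and above which $\lim F_n>0$.

Start from $\beta=1$, and multiply all bridge rates by $e^h$ and all cut rates by $e^{-h}$. Up to a rescaling of time, this gives $\beta=e^{\pm2h}$. The rescaling affects neither $m$ nor exponential decay.

Let $F$ indicate the event defining $\theta_n$. Let $\omega_e$ indicate the presence of a bridge or the absence of a cut. Then

$$\frac{d\theta_n}{dh}=\sum_e{\rm Cov}(F,\omega_e),$$

and every term is nonnegative.

For $1\le k\le n$, the value of $F$ is determined by exploring the clusters of $\partial\Lambda_k$ inside $\Lambda_n$. A variable is queried only if one of its endpoints is connected to $\partial\Lambda_k$. For an endpoint at distance $d$ from $\partial\Lambda_k$, comparison with a wired box bounds this probability by $\theta_l$, where $l=\lfloor\min(d,n/2)\rfloor$. Averaging (i) over $k$ gives

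$$\theta_n(1-\theta_n)\le\frac Cn\Big(\sum_{l<n}\theta_l\Big)\frac{d\theta_n}{dh}.$$

For $h$ in a compact interval, $1-\theta_n\ge1-\theta_1\ge c$. So (ii) applies to a constant multiple of $\theta_n$. ∎

Let $u$ and $v$ be time-zero points of one of the graphs on the ring. Let $I_u$ be the set of time-zero points of that graph within $R$ columns of $u$, and likewise $I_v$.

**Lemma 4.** *Suppose $\theta_n$ decays exponentially for the dual graph. Then $I_u$ is connected to $I_v$ with probability at least $1-Ce^{-cR}$, and $u$ is connected to $v$ with probability at least $c$. The constants do not depend on $u$, $v$ or $N$.*

*Proof.* Follow the shorter time-zero arc from $I_u$ to $I_v$. For each dual point $w$ on it, let $d(w)\ge R$ be the distance to $\{u,v\}$. The dual cluster of $w$ has radius at least $d(w)-1$ with probability at most $\theta_{\lfloor d(w)/2\rfloor}$. These probabilities sum to at most $Ce^{-cR}$.

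If none of these events occurs, none of the clusters surrounds $u$ or $v$. The outer boundaries of the outermost ones then form a path from $I_u$ to $I_v$.

Now fix a large $R$. With probability bounded below, during the times $[-1,1]$ the columns of $I_u$ have no cuts and each neighboring pair is bridged. The same holds for $I_v$. The FKG inequality finishes the proof. ∎

The next lemma adapts the known exclusion between order and disorder parameters [24].

**Lemma 5.** *For $\alpha\ne\alpha'$, the magnetizations $m^\alpha_e$ and $m_o^{\alpha'}$ cannot both be positive on an open interval of $\beta$.*

*Proof.* Suppose they are. The ground-state energy per cell is concave in $\beta$, so we can choose a point of the interval where it is differentiable.

Let $\langle\cdot\rangle_e$ and $\langle\cdot\rangle_o$ denote the limits of open chains paired by even and by odd bonds. In the even picture these have free and plus ends respectively. By (2.2) the limits of odd strings exist, and $\langle g^\nu_b\rangle_o\ge\langle g_b^\nu\rangle_e$ for odd $b$ and each axis $\nu$. The sums over $\nu$ agree, since both equal $-4$ times the derivative of the energy. So equality holds for each $\nu$.

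Let $D_n$ be the odd $\alpha'$-string of length $n$. By (2.2), $\langle D_n\rangle_o\ge(m_o^{\alpha'})^2>0$. Apply (2.3) with $s_A=D_n$ and $s_B=D_{n+1}$, whose product is a single $g_b^{\alpha'}$. The left side vanishes, so by induction

$$\langle D_n\rangle_e=\langle D_n\rangle_o\ge(m_o^{\alpha'})^2.\tag{5.1}$$

In the odd picture, $\langle\cdot\rangle_e$ is the plus state and $D_n$ is a product of $n$ flips $f^{\alpha'}$. Thus $D_n$ anticommutes with the average $M$ of $s^\alpha$ over those $n$ columns. Writing $m=m_e^\alpha$, we get

$$m\,|\langle D_n\rangle_e|\le\langle(M-m)^2\rangle_e^{1/2}.$$

The right side tends to zero, because $\langle s^\alpha_js^\alpha_k\rangle_e\to m^2$ at large distance. The lower bound for this limit is (2.2), and the upper bound follows by pinning a column midway between $j$ and $k$. This contradicts (5.1). ∎

### B. Region $\lambda\ge0$, $\beta>0$

For family $i$, let $\beta_i$ be the threshold of the odd-column graph and $\beta_i^*$ that of its dual. These graphs have $m>0$ for $\beta<\beta_i$ and for $\beta>\beta_i^*$ respectively.

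For $\beta>\beta_i$, Lemma 4 gives long connections in the dual graph on large rings. Its $\theta_n$ then stays bounded below, so $\beta_i^*\le\beta_i$. Lemma 5 excludes strict inequality. We define

$$\beta_-=\beta_1=\beta_1^*,\qquad\beta_+=\beta_2=\beta^*_2.$$

For $\lambda\le1$, exchanging $x$ and $y$ exchanges the families, so $\beta_-=\beta_+$. For $\lambda>1$, the two odd-column graphs have the same cuts, and every bridge of family 1 is a bridge of family 2. Hence $\beta_-\le\beta_+$.

Away from its threshold, each family has exponential decay in one graph and, by Lemma 4, order in the other. The string along the third axis is the product of the $x$- and $a$-strings. It decays if either factor does, and by FKG it is ordered if both are. This proves all the statements about strings in this quadrant.

It remains to prove Néel order for $\beta_-<\beta<\beta_+$, which forces $\lambda>1$. The operator $4(-1)^{i-j}S^z_iS^z_j$ is the product of $g^z_b$ over the bonds between $i$ and $j$. It is thus an odd $z$-string times an even $z$-string. Its expectation is the probability that a connection $\mathcal E$ occurs in family 1 and that two points $u,v$ are connected in family 2.

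By Lemma 4, $\mathcal E$ has probability at least some $c_1>0$. Choose $R$ so that $I_u$ fails to connect to $I_v$ with probability less than $c_1/4$. Choose $t_0>0$ so that the columns of $I_u\cup I_v$ are cut during $[-t_0,t_0]$ with probability less than $c_1/4$. With probability at least $c_1/2$, the event $\mathcal E$ then occurs, the two sets are connected, and there is no such cut.

Now condition on all marks except the single $p^z$ marks, which do not affect family 1. With conditional probability at least $c$, these marks bridge every neighboring pair in $I_u$ and in $I_v$ during $[-t_0,t_0]$. This event is positively correlated with the connection of $I_u$ to $I_v$. Together the events connect $u$ to $v$, which proves item 3.

### C. The gap, including $\beta<0$ or $\lambda<0$

Fix $\lambda\ge0$ and $|\beta|<\beta'<\beta''<\beta_-(\lambda)$. At $\beta''$ all even strings are bounded below by some $c_0>0$. Let $\chi\neq1$.

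*Step 1: a twist costs energy.* We adapt the surface-tension argument of Lebowitz and Pfister [25]. Work in the odd picture at $\beta'$, with the even-bond couplings multiplied by $\kappa\in[\beta'/\beta'',1]$. By (2.2), the even strings are still at least $c_0$. Put

$$\delta(\kappa)=E(\chi,1)-E(1,1)\ge0.$$

The twist $\chi$ reverses $s^x$ or $s^y$, and by symmetry we may assume it reverses $s^x$. Number the columns $0,\dots,N-1$, with the twist on the last bond. Let $e_j$ and $d_j$ be the values of $\langle s^x_0s^x_j\rangle$ without and with the twist. Set $e_N=1$ and $d_N=-1$.

By (2.3), the twist lowers $\langle g^x\rangle$ on the bond after column $j$ by at least

$$|e_jd_{j+1}-d_je_{j+1}|\ge c_0^2\,\Big|\frac{d_{j+1}}{e_{j+1}}-\frac{d_j}{e_j}\Big|.$$

By (2.2), it raises no $\langle g^\alpha\rangle$ on an even bond. The ratio $d_j/e_j$ runs from $1$ to $-1$, so $d\delta/d\kappa\ge c_0^2/2$. Therefore

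$$E_{\beta'}(\chi,1)-E_{\beta'}(1,1)\ge\delta_0:=\tfrac12c_0^2(1-\beta'/\beta'').\tag{5.2}$$

*Step 2: a charge costs little.* In the same picture, choose $\alpha$ so that $M=\sum_js^\alpha_j$ has charge $\chi$. Applying $M$ to the ground state gives a trial state [26], and

$$E_{\beta'}(1,\chi)-E_{\beta'}(1,1)\le\frac{\langle[M,[H,M]]\rangle}{2\langle M^2\rangle}\le\frac CN.\tag{5.3}$$

*Step 3: comparison.* Pass to the even picture. There the couplings at $\beta$, with or without a twist, are bounded in modulus by those at $\beta'$.

Since the ground state is positive, the vectors obtained by applying the $s_A$ to it span the whole space. The lowest excitation of charge $\chi$ is therefore the slowest decay rate of $\langle s_A(0)s_A(t)\rangle$ among the $s_A$ of that charge. By (2.2) and (5.2),

$$E_\beta(\chi,\chi)-E_\beta(1,\chi)\ge\delta_0.$$

Apply (2.4) to the reversal that removes the twist. With (5.3) this gives

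$$E_\beta(1,1)-E_\beta(1,\chi)\le C/N.$$

For large $N$, the ground state of (1.1) is thus unique and lies in the sector $(1,1)$. The other three sectors lie at least $\delta_0/2$ higher.

*Step 4: neutral excitations.* Each vector $S^\alpha_j\psi_0$ lies in one of those three sectors. By Lemma 1, so does some vector of the first excited level. Hence $\Delta_N\ge\delta_0/2$.

The odd strings at $\beta$ decay by (2.2). An even string is a product of flips, and inserting it reverses a set of couplings in the time direction. By (2.4), its expectation at $\beta$ is at least its expectation at $\beta'$. This proves item 1.

For item 2, exchange the parities. Steps 1 and 2 are carried out at $(|\lambda|,\beta)$, scaling the odd-bond couplings. Step 3 compares the couplings $(1,1,\lambda)$ with $(1,1,|\lambda|)$ in the odd picture.

### D. The transition lines

Suppose first that $\beta_-<\beta_+$. Between the lines, applying the staggered magnetization to the ground state gives $\Delta_N\le C/N$, as in (5.3). If $\Delta_N$ stayed bounded below along a subsequence at $\beta_\pm$, Theorem 2 would give the same at nearby interior points. So $\Delta_N\to0$ on the closed interval.

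Suppose next that $\beta_-=\beta_+$ and that $\Delta_N$ stays bounded below there along a subsequence. Consider

$$H_\sigma=(1-\sigma)H_{\rm even}+\sigma H_{\rm odd},\qquad0\le\sigma\le1,$$

where $H_{\rm even}$ and $H_{\rm odd}$ are the two sums in (1.1). Along that subsequence every $H_\sigma$ is gapped, by items 1 and 2 and by inspection at the endpoints. By Sec. IV B and compactness, the gap is bounded below uniformly in $\sigma$ for large $N$.

We now use the twist argument of Lieb, Schultz and Mattis in Tasaki's form [27]. Let

$$U=\exp\Big(\frac{i\pi}N\sum_{k=0}^{2N-1}kS^z_k\Big).$$

A $\pi$ rotation about $x$ sends $U$ to $U^\dagger$. Hence $\langle U\rangle$ is real, and the first-order terms cancel in $\langle U^\dagger H_\sigma U\rangle-E_0$, which is at most $C/N$. The gap then implies $1-\langle U\rangle^2\le C/N$.

For large $N$, the continuous function $\langle U\rangle$ therefore cannot change sign. But it equals $\cos^N(\pi/2N)$ at $\sigma=0$ and $-\cos^N(\pi/2N)$ at $\sigma=1$. This contradiction shows that $\Delta_N\to0$. The square-root bound in item 4 now follows from Theorem 2.

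Finally, suppose $\beta_0=\lim_{\lambda\downarrow0}\beta_\pm(\lambda)$ exceeded $\beta_\pm(0)$. The point $(0,\beta_0)$ would be gapped by item 2, and so would a neighborhood by Theorem 2. That neighborhood contains points of the transition line, which is impossible. This completes the proof of Theorem 1. ∎

## VI. Summary and discussion

For all antiferromagnetic couplings we have proved the sequence of phases that Ref. [1] inferred from series expansions, with the Néel phase occupying exactly the interval between $\beta_-$ and $\beta_+$. The Haldane and dimer phases have a unique gapped ground state up to their boundaries, where the gap closes continuously. Their reflections in $\beta=0$ and in $\lambda=0$, respectively, belong to the same phases. Lemmas 1 and 2 do not use the one-dimensional geometry and hold for Hamiltonians of the form (4.1) on any finite graph.

Several claims of Ref. [1] are not proved here.

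- The lines are expected to separate at $\lambda=1$. We show only that they coincide for $\lambda\le1$ and differ for $\lambda>4$.
- We do not determine the universality classes. Our only statement about critical indices is that the gap exponent is at least $1/2$.
- The transition lines for $\beta<0$ or $\lambda<0$ are not located, and the $XY$-like phase is not constructed. In particular, the possibility of a critical fan near $\lambda=-1$ remains open. Theorem 2 does apply to the boundary of every phase with a unique gapped ground state in these regions.
- On the isotropic line, the range $-\infty<\beta\le-1$ between our result and the Haldane gap of Ref. [8] is not covered.
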